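\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{conj}{Conjecture}

\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\cores}{\operatorname{cores}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\OO}{\mathscr O}
\newcommand{\XX}{\mathscr X}
\newcommand{\PP}{\mathscr P}
\newcommand{\II}{\mathscr I}
\newcommand{\VV}{\mathscr V}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rr}{\mathfrak r}

\begin{document}

\title[Reduced Whitehead groups]{Local-global principle for reduced Whitehead groups over function fields of curves over global fields}
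\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global field, $F$ the function field of a curve over $K$ and $A$ a central simple algebra over $F$ of index prime to the characteristic. We prove that $SK_1(A)$ satisfies a local-global principle with respect to the places of $K$, and that the local groups vanish at all places not dividing the index. In particular, Suslin's conjecture on the triviality of $SK_1(A)$ holds over function fields of surfaces over finite fields, for every index prime to the characteristic.
\end{abstract}

\maketitle

Let $A$ be a central simple algebra over a field $F$. The reduced Whitehead group $SK_1(A)$ is the kernel of the reduced norm $K_1(A)\to F^*$. It is the group of $R$-equivalence classes of $SL_1(A)$, and its triviality is the Kneser--Tits problem for groups of type $^1\!A_n$ (cf.\ \cite{Gi}). Wang proved that $SK_1(A)$ is trivial if $F$ is a global field or if the index of $A$ is square free (\cite{Wa}). It is also trivial in cohomological dimension 2 (\cite{Ya}, \cite{MS}), where the Kneser--Tits problem is now settled for groups of all types (\cite{Ce}). Platonov constructed examples with $SK_1(A)\neq 1$ in cohomological dimension 4 (\cite{Pl}). The remaining case is the subject of a conjecture of Suslin (\cite{Su}).

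\begin{conj}
If $F$ has cohomological dimension at most $3$, then $SK_1(A)=1$ for every central simple algebra $A$ over $F$.
\end{conj}

The conjecture holds for algebras of degree 4, by theorems of Rost and Merkurjev (\cite[\S 17]{KMRT}, \cite{Me}). For larger degrees, the known results concern fields built from a henselian valuation. The tame case over 2-local fields is due to Platonov (\cite{Pl}, cf.\ \cite{So}). Parimala and Suresh proved its unitary analogue in their work on local-global principles for classical groups over function fields of $p$-adic curves (\cite{PS2}). Over such a function field, Bhaskhar proved the conjecture for algebras of prime period $\ell\neq p$ in the presence of a primitive $\ell^2$-th root of unity (\cite{Bh}).

The arithmetic of classical groups over $p$-adic curves rests on patching (\cite{PPS}, \cite{PS2}, \cite{Bh}). For curves over global fields, patching is not available. Moreover, an algebra may be split everywhere locally without being split, since Tate--Shafarevich groups of Jacobians give such algebras. The aim of this paper is to treat $SK_1$ over these fields, with no restriction on the period or on roots of unity. We prove the following.

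\begin{theorem}[cf.\ \ref{surfaces}]\label{A}
Let $F$ be the function field of a surface over a finite field and $A$ a central simple algebra over $F$ of index prime to $\mathrm{char}(F)$. Then $SK_1(A)=1$.
\end{theorem}

This is a consequence of a local-global principle and a local result.

\begin{theorem}[cf.\ \ref{lgp}]\label{B}
Let $K$ be a global field and $C$ a smooth projective geometrically connected curve over $K$. Let $A$ be a central simple algebra over $K(C)$ whose index is not divisible by $\mathrm{char}(K)$. Then the map
$$SK_1(A)\to\prod_v SK_1(A\otimes K_v(C))$$
is injective, where $v$ runs over the places of $K$.
\end{theorem}

\begin{theorem}[cf.\ \ref{local}]\label{C}
Let $F$ be the function field of a curve over a nonarchimedean local field and $A$ a central simple algebra over $F$ of index prime to the residue characteristic. Then $SK_1(A)=1$.
\end{theorem}

Theorem \ref{B} allows real places and places dividing the index, so it applies to every algebra over $\mathbb Q(t)$. Together with Theorem \ref{C}, it shows that over a number field only the places dividing the index can contribute to $SK_1(A)$ (\ref{numberfields}). We do not prove in general that the local groups vanish at these places. Thus, for curves over number fields, we reduce the triviality of $SK_1$ to the case of $p$-primary algebras over $p$-adic curves, but we do not settle it in full.

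The paper is organized as follows. The plan is to replace an element of reduced norm one by its characteristic polynomial, and to deform the polynomial instead of the element. In \S\ref{recip} we attach to suitable polynomials classes in $K_1(A)$, and we show by a reciprocity law that these classes do not change under small perturbations. In \S\ref{orders} we prove a result on congruence subgroups of orders. It allows us to approximate local relations by global elements whose poles lie only at points where $A$ splits. In \S\ref{twodim} and \S\ref{localsec} we prove Theorem \ref{C}. In \S\ref{split} we show that the reduced norm is bijective on $K_1$ of an algebra which is split everywhere locally. Because of this, the polynomials of \S\ref{recip} need only satisfy local conditions. We prove Theorem \ref{B} in \S\ref{global} and derive the consequences in \S\ref{conseq}.

Several ideas are borrowed. Choosing a polynomial with a given constant term and a given local behaviour goes back to Eichler (\cite{Ei}). The symbol of \S\ref{recip} is modelled on those of Bass--Milnor--Serre and Rosset--Tate (\cite{BMS}, \cite{RT}). The use of leading terms in \S\ref{twodim} follows Hazrat and Wadsworth (\cite{HW}). The induction on symbols in \S\ref{split} adapts the argument of Merkurjev and Suslin for fields of cohomological dimension 2.

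\section{Preliminaries}\label{prelim}

We refer to \cite[\S 22, \S 23]{Dr} for the basic properties of $K_1(A)$. The group $SK_1(A)$ is killed by $\ind(A)$ and is the product of the corresponding groups of the primary components of $A$. Hence, until \S\ref{conseq}, \emph{we fix a prime $\ell\neq\mathrm{char}(F)$ and assume that the degree $r$ of $A$ is a power of $\ell$, with $r>1$.} The letter $N$ denotes a power of $\ell$.

For a finite extension $E/F$, the transfer $\cores:K_1(A_E)\to K_1(A)$ satisfies $\Nrd\circ\cores=N_{E/F}\circ\Nrd$. Its composite with the restriction is multiplication by $[E:F]$. So injectivity and surjectivity of $\Nrd:K_1(A)\to F^*$ can be checked after an extension of degree prime to $\ell$. In particular, after a purely inseparable extension, we may assume that our function fields come from smooth projective geometrically connected curves. We count $\mathbb R$ and $\mathbb C$ among the local fields.

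\begin{lemma}\label{powers}
Suppose that $F$ has only finitely many roots of unity of $\ell$-power order. If $\xi\in SK_1(A)$ is an $N$-th power in $K_1(A)$ for every $N$, then $\xi=1$.
\end{lemma}

\begin{proof}
Let $e$ be the number of these roots of unity and write $\xi=\eta^{er}$. Then $\Nrd(\eta)^e=1$. Hence $\eta^e\in SK_1(A)$ and $\xi=1$.
\end{proof}

\begin{lemma}[cf.\ \cite{Wa}, \cite{Ya}]\label{wang}
If $\Nrd(A_E^*)=E^*$ for every finite extension $E/F$, then $SK_1(A)=1$.
\end{lemma}

\begin{proof}
We may assume that $A$ is a division algebra, and we use induction on its degree. Let $\Nrd(g)=1$. After an extension of degree prime to $\ell$, a maximal subfield containing $g$ contains a cyclic extension $L/F$ of degree $\ell$. Let $B$ be the centralizer of $L$ and let $u\in A^*$ induce a generator $\sigma$ of $\mathrm{Gal}(L/F)$. By Hilbert 90, $\Nrd_B(g)=\sigma(b)/b$ for some $b\in L^*$. Write $b=\Nrd_B(x)$. Then $g[u,x]^{-1}\in B$ has reduced norm one in $B$, and we conclude by induction.
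\end{proof}

\begin{lemma}[cf.\ \cite{Pl}]\label{cdvf}
Let $F$ be a complete discretely valued field whose residue field $\kappa$ is a local or global field of characteristic not $\ell$. Then $SK_1(A)=1$.
\end{lemma}

\begin{proof}
We may assume that $A$ is a division algebra. The centre $\kappa_1$ of the residue algebra $\bar A$ is cyclic over $\kappa$, and conjugation by a parameter $\Pi$ of $A$ induces a generator $\sigma$ of the Galois group. Let $\Nrd(g)=1$. Then $g$ is a unit and $N_{\kappa_1/\kappa}\Nrd(\bar g)=1$. So $\Nrd(\bar g)=\sigma(b)/b$ for some $b\in\kappa_1^*$.

The set of real places at which $\bar A$ ramifies is stable under $\sigma$, and the sign of $b$ is constant on its orbits. Multiplying $b$ by an element of $\kappa^*$, we may therefore assume that $b=\Nrd(\bar x)$ for a unit $x$ of $A$. Dividing $g$ by $[\Pi,x]$, we get $\Nrd(\bar g)=1$. Since $SK_1(\bar A)=1$, we may further assume that $\bar g=1$. Then $g$ is the $r$-th power of a principal unit, which has reduced norm one. Hence the class of $g$ is trivial.
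\end{proof}

\begin{cor}\label{approx}
Let $\Sigma$ be a finite set of discrete valuations of $F$ whose residue fields are local or global fields of characteristic not $\ell$. Let $\mathfrak a\subset A$ be dense in $\prod_{x\in\Sigma}A\otimes F_x$. Let $m\geq3$ and $g\in SL_m(A)$. Then there is a product $e$ of elementary matrices with off-diagonal entries in $\mathfrak a$ such that $ge$ is arbitrarily close to $1$ at $\Sigma$.
\end{cor}

\begin{proof}
By (\ref{cdvf}), $g^{-1}$ is a product of elementary matrices over each $F_x$. Inserting identity factors, we may assume that these products have the same shape for all $x\in\Sigma$. We then approximate the entries.
\end{proof}

\begin{lemma}\label{zeros}
Let $\mathcal D$ be a set of discrete valuations of $F$ with infinite residue fields, such that each element of $F^*$ is a unit at almost all of them. Let $\Sigma\subset\mathcal D$ be finite, $L/F$ finite separable and $\varphi_0\in L$. Then there is $\varphi\in L^*$, arbitrarily close to $\varphi_0$ above $\Sigma$, such that every zero $y$ of $\varphi$ above some $x\in\mathcal D\setminus\Sigma$ has residue field $\kappa(y)=\kappa(x)$.

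If $\mathcal D$ is the set of primes of a Dedekind domain $R$ and $\varphi_0$ is integral over $R$, then $\varphi$ can be chosen integral over $R$.
\end{lemma}

\begin{proof}
After a small change of $\varphi_0$, we have $L=F(\varphi_0)$. Let $\Sigma'$ be the finite set of $x\notin\Sigma$ at which the minimal polynomial of $\varphi_0$ is not integral or has inseparable reduction. Choose $t\in F$, small at $\Sigma$ and integral at $\Sigma'$, such that $\varphi=\varphi_0+t$ is nonzero and has no zero above $\Sigma'$. In the Dedekind case we choose $t\in R$.

Let $y$ be a zero of $\varphi$ above $x\notin\Sigma\cup\Sigma'$. Then $t$ is integral at $x$, and $\kappa(y)$ is generated over $\kappa(x)$ by $\bar\varphi_0=-\bar t$.
\end{proof}

Let $k$ be a local field, $C$ a smooth projective curve over $k$ and $\gamma\in\Br(k(C))$ of $\ell$-power order. Let $Z$ be a finite set of closed points of $C$ containing the ramification of $\gamma$. A closed point $x\notin Z$ is called \emph{split} if $\gamma(x)=0$. The \emph{support} of $\gamma$ is the set
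$$W=\{y\in (C\setminus Z)(\bar k)\mid \gamma(y)\neq0\text{ in }\Br(k(y))\}.$$

\begin{lemma}\label{support}
With this notation, the following hold.
\begin{enumerate}
\item[(i)] If $W$ is empty, then $\gamma=0$.
\item[(ii)] A function in $k(C)$ all of whose poles are split is bounded on $W$.
\item[(iii)] Let $P_0\in k[T]$ be monic and separable, such that $k(C)[T]/(P_0)$ splits $\gamma$. There is $\epsilon>0$ with the following property. If $P\in k(C)[T]$ is monic and separable of the same degree, and the coefficients of $P-P_0$ have absolute value $<\epsilon$ on $W$, then $k(C)[T]/(P)$ splits $\gamma$. If $k$ is nonarchimedean and $P_0$ is integral with separable reduction, one can take $\epsilon=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x\in Z$. To compute the residue $\chi$ of $\gamma$ at $x$, we may extend $k$ to $\kappa(x)$. Over the henselization at $x$ we have $\gamma=\gamma_0+(\chi,t)$, with $\gamma_0$ constant and $t$ a parameter. Evaluating at rational points near $x$ gives $\gamma_0+(\chi,a)=0$ for all small $a\neq0$. By local class field theory, $\chi=0$ and $\gamma_0=0$. So $\gamma$ lies in $\Br(C)$ and vanishes at all closed points. Hence $\gamma=0$, by the theorems of Lichtenbaum and Saito if $k$ is nonarchimedean (\cite{Li}, \cite[\S 9]{Sa}), and of Witt and Tsen otherwise (\cite{Wi}).

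(ii) If $x$ is split, then $\gamma$ vanishes on an \'etale neighbourhood of $x$ with the same residue field. By the inverse function theorem, every $y\in C(\bar k)$ close enough to a point above $x$ lifts to a $k(y)$-point of this neighbourhood. Hence $W$ avoids a neighbourhood of each pole.

(iii) Consider the curves with function fields the factors of $k(C)[T]/(P)$. Apart from finitely many, their points are pairs $(y,\theta)$ with $\theta$ a root of the specialization of $P$ at $y$. If $y\notin W$, then $\gamma$ vanishes at this point. If $y\in W$, then $k(y,\theta)$ contains a root of $P_0$ by Krasner's lemma, and again $\gamma$ vanishes. For $k=\mathbb R$ and $W\neq\emptyset$ we use instead that $P_0$, and hence every nearby polynomial, has no real root. Now apply (i).
\end{proof}

\section{A reciprocity law for polynomials}\label{recip}

We call a finite extension $E/F$ \emph{good} if $\Nrd:K_1(A_{E'})\to E'^*$ is bijective for every finite extension $E'/E$. Splitting fields of $A$ are good. A polynomial $P\in F[T]$ is \emph{good} if it is monic and separable of even degree, and all factors of $E_P=F[T]/(P)$ are good. For $P$ good and $Q\in F[T]$ prime to $P$, put
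$$(Q\,|\,P)=\cores_{E_P/F}\big(\Nrd^{-1}(Q \bmod P)\big)\in K_1(A).$$
This symbol is multiplicative in $Q$ and depends only on $Q$ modulo $P$.

Suppose that $P$ is the reduced characteristic polynomial of $g\in GL_m(A)$. Then $A^m$ is a module of reduced rank one over the split algebra $A\otimes E_P$, on which $g$ acts as the scalar $T$. Hence $(T\,|\,P)$ is the class of $g$.

\begin{lemma}\label{reciprocity}
If $P$ and $Q$ are good and coprime, then $(Q\,|\,P)=(P\,|\,Q)$.
\end{lemma}

\begin{proof}
The factors of $E=E_P\otimes E_Q$ are good. Let $\theta,\theta'\in E$ be the two images of $T$. Since $N_{E/E_P}(\theta-\theta')=Q(\theta)$, we have $(Q\,|\,P)=\cores_{E/F}\Nrd^{-1}(\theta-\theta')$. In the same way, $(P\,|\,Q)=\cores_{E/F}\Nrd^{-1}(\theta'-\theta)$. The two agree because $N_{E/E_P}(-1)=1$.
\end{proof}

Now let $F=K(C)$, where $K$ is a global field or a nonarchimedean local field. We fix the following data.

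By Tsen's theorem there is a finite separable extension $K'/K$ such that $K'(C)$ splits $A$. Enlarging $K'$, we assume that $2r$ divides $d=[K':K]$. Put $n=2d$ and $m=n/r\geq4$. Choose a generator $\theta$ of $K'/K$ which is not conjugate to $\theta^{-1}$. Embed $K'(C)$ in $M_{m/2}(A)$ and let
$$g_0=\diag(\theta,\theta^{-1})\in SL_m(A).$$
The reduced characteristic polynomial $P_0$ of $g_0$ lies in $K[T]$. It is good of degree $n$, with $P_0(0)=1$ and $(T\,|\,P_0)=1$.

The minimal polynomials of the generators of $K'/K$ are Zariski dense among the monic polynomials of degree $d$. Choose $Q_0,\dots,Q_d$ among them, linearly independent and prime to $P_0$. These polynomials are good. We say that $P\in F[T]$ is \emph{admissible} if it is good of degree $n$ and prime to $TQ_0\cdots Q_d$.

\begin{prop}\label{chain}
For every $N$ there are finitely many polynomials
$$\Phi_k\in K[X_1,\dots,X_{n-1},Y][T],$$
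homogeneous of degree $N$ in $(X,Y)$ and of degree $<n$ in $T$, with the following property. Let $X_i\in F$ and $Y\in F^*$ be such that all the $P_0+\Phi_k(X,Y)$ are admissible. Then
$$P=P_0+Y^{N-1}(X_1T+\dots+X_{n-1}T^{n-1})$$
is good, and $(T\,|\,P)$ is an $N$-th power in $K_1(A)$.
\end{prop}

\begin{proof}
We write $\equiv$ for equality modulo $N$-th powers. Suppose that $P'$ and $P''$ are admissible and that
$$P''-P'=\varepsilon\eta^NT^aQ_j,\qquad \varepsilon=\pm1,\ \eta\in F^*.$$
Then $P'$ and $P''$ are coprime, and (\ref{reciprocity}) gives
$$(-\varepsilon\eta^NT^aQ_j\,|\,P'')=(P'\,|\,P'')=(P''\,|\,P')=(\varepsilon\eta^NT^aQ_j\,|\,P').$$
It also gives $(Q_j\,|\,P'')=(P''\,|\,Q_j)=(P'\,|\,Q_j)=(Q_j\,|\,P')$. Therefore
\begin{equation}\label{step}
(-\varepsilon T^a\,|\,P'')\equiv(\varepsilon T^a\,|\,P').
\end{equation}
The case $a=0$, $\varepsilon=1$ shows that $(-1\,|\,P'')\equiv1$ whenever $P''$ and $P''-Y^NQ_0$ are admissible.

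The subring $K_0$ of $K$ generated by the $N$-th powers is an infinite field. By Vandermonde's determinant, $NXY^{N-1}$ is a $K_0$-linear combination of forms $(X+bY)^N$ with $b\in K_0$. Taking $Y=1$, we see that $K_0=K$. Hence, for every $c\in K$, the form $cXY^{N-1}$ is a sum of terms $\pm\eta^N$, with $\eta$ a linear form over $K$.

Each of $T,\dots,T^{n-1}$ is a $K$-linear combination of the $T^aQ_j$ with $a\in\{1,d-1\}$. We thus get an identity
$$Y^{N-1}\sum_i X_iT^i=\sum_{\nu=1}^s\varepsilon_\nu\,\eta_\nu(X,Y)^N\,T^{a_\nu}Q_{j_\nu}$$
in which the $\eta_\nu$ are linear forms over $K$ and the $a_\nu$ are prime to $\ell$. We take for the $\Phi_k$ the partial sums of the right side, starting with $0$, together with these partial sums minus $Y^NQ_0$.

Under our hypothesis, the partial sums give a chain of admissible polynomials from $P_0$ to $P$. Each member $P'$ of the chain satisfies $(-1\,|\,P')\equiv1$. By (\ref{step}), the symbol $(T\,|\,P')$ is constant along the chain modulo $N$-th powers. Since $(T\,|\,P_0)=1$, the result follows.
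\end{proof}

\section{Congruence subgroups of orders over Dedekind domains}\label{orders}

Let $R$ be a Dedekind domain with field of fractions $F$. Assume that $\ell$ is invertible in $R$ and that the residue fields of $R$ at the nonzero primes are local fields. Let $\Lambda$ be a hereditary $R$-order in $A$. Let $Z$ be a nonempty finite set of primes outside of which $\Lambda$ is Azumaya, and let $I$ be a nonzero ideal with support $Z$.

A prime $x\notin Z$ is \emph{split} if $\Lambda/x\Lambda$ is a matrix algebra over $\kappa(x)$. Let $R'$ be the Dedekind domain of elements of $F$ having poles only at split primes, and put $\Lambda'=\Lambda\otimes_R R'$. We write $GL_m(\Lambda',I)$ for the congruence subgroup of level $I\Lambda'$.

\begin{theorem}\label{congruence}
Let $m\geq3$ and $g\in GL_m(\Lambda',I)$. Suppose that the class of $g$ in $K_1(A)$ is trivial. Then, for every $N$, $g$ is a product of $N$-th powers of elements of $GL_m(\Lambda',I)$.
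\end{theorem}

For a prime $x$, let $\rr_x$ be the radical of the completion $\hat\Lambda_x$ and let $\bar\Lambda_x=\hat\Lambda_x/\rr_x$. The invertible bimodule $\rr_x$ induces an automorphism $\sigma$ of the $K$-groups and of the centre of $\bar\Lambda_x$. We use the following standard facts (cf.\ \cite[\S 39]{Re}).
\begin{itemize}
\item $\sigma$ permutes the simple modules transitively, and its fixed ring in the centre is $\kappa(x)$.
\item If $\bar\Lambda_x$ is a product of matrix algebras over fields, then the dimensions of its simple modules over $\kappa(x)$ add up to $r$.
\end{itemize}
Both can be checked over an unramified extension of $F_x$ which splits $A$.

Let $L/F$ be a finite separable splitting field of $A$ and $R'_L$ the integral closure of $R'$ in $L$. If $y$ is a prime of $L$ above $x\notin Z$ and $\kappa(y)=\kappa(x)$, then $x$ is split. By (\ref{zeros}), it follows that every unit of a proper quotient of $R'_L$ lifts to a unit of $R'_L$. So $R'_L$ has stable rank one, and $K_1(R'_L)\to L^*$ is injective.

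Let $\VV$ be a $\Lambda'\otimes R'_L$-lattice in the simple $A_L$-module. The exact functor $\VV\otimes_{R'_L}-$ maps the localization sequence of $R'_L$ to that of $\Lambda'$ (\cite[\S 5]{Qu}).

Every finite separable splitting field of $A\otimes F_x$ is the completion of such an $L$ at a prime above $x$. To see this, embed a product of copies of it as a maximal \'etale subalgebra in some $M_k(A)\otimes F_x$, and approximate a generator by an element of $M_k(A)$.

\begin{lemma}\label{K1}
The class of $g$ in $K_1(\Lambda')$ is trivial.
\end{lemma}

\begin{proof}
By the localization sequence, this class is a product $\prod\iota_x(u_x)$ over finitely many primes of $R'$, where $u_x\in K_1(\bar\Lambda_x)$ and $\iota_x$ is the transfer. For a semisimple $\hat\Lambda_x$-module $M$, we have $\mathrm{Tor}_0(\bar\Lambda_x,M)=M$ and $\mathrm{Tor}_1(\bar\Lambda_x,M)=\rr_x\otimes M$. So the image of $g$ in $K_1(\bar\Lambda_x)$ is $u_x/\sigma(u_x)$. For $x\in Z$ this image is trivial, and for $x\notin Z$ we have $\sigma=1$. Thus every $u_x$ is invariant under $\sigma$. It suffices to show that $\iota_x$ kills the invariants.

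Put $\kappa=\kappa(x)$. Since $\kappa$ is a local field, the reduced norm embeds the invariants in $\kappa^*$. Write $A\otimes F_x\sim A_0\otimes(\chi,\pi)$, with $A_0$ and $\chi$ unramified and $\pi$ a parameter. If $\kappa=\mathbb R$ and $\chi\neq0$, choose $\pi$ so that $A_0$ is split. Then the reduced norm of any invariant is a reduced norm from the residue algebra $\bar A_0$. So it equals $N_{\lambda/\kappa}(c)$, for some finite separable splitting field $\lambda$ of $\bar A_0$ and some $c\in\lambda^*$.

Let $F_\lambda/F_x$ be the unramified extension with residue field $\lambda$, and $\OO_\lambda$ its valuation ring. Choose $L$ with a prime $y$ above $x$ such that $L_y=F_\lambda(\pi^{1/r})$. The image of $c\in K_1(\kappa(y))$ in $K_1(R'_L)$ is trivial, since it dies in $L^*$. Hence $\iota_x$ kills the class $u$ of the automorphism $c$ of $\VV/y\VV$.

We compute $u$ over the hereditary order $\hat\Lambda_x\otimes\OO_\lambda$, whose semisimple quotient is a product of matrix algebras over fields. The lattices $\hat\VV_y$ and $y\hat\VV_y$ are isomorphic, so the class of $\VV/y\VV$ in $K_0$ is invariant under $\sigma$. This module has dimension $r$ over $\lambda$. Therefore every simple module occurs in it exactly once. It follows that $u$ has reduced norm $N_{\lambda/\kappa}(c)$, so $u$ is the given invariant.
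\end{proof}

\begin{lemma}\label{K2}
The map $K_2(\Lambda')\to K_2(\Lambda/I\Lambda)/N$ is surjective.
\end{lemma}

\begin{proof}
The relative $K$-groups of a nilpotent ideal in a $\mathbb Z[1/\ell]$-algebra are uniquely $\ell$-divisible (\cite{We}). So the target is $\bigoplus_{x\in Z}K_2(\bar\Lambda_x)/N$.

Let $M$ be a simple $\bar\Lambda_x$-module and $D$ its division algebra of endomorphisms. The centre of $D$ is a local field. Hence the corresponding summand of $K_2(\bar\Lambda_x)$ is generated by the images of the symbols $\{a,b\}\in K_2(\lambda)$, where $\lambda$ runs over the maximal subfields of $D$. This is proved in \cite{RS} in the nonarchimedean case, and in \cite{AD} for the real quaternions.

The unramified extension $F_\lambda/F_x$ splits $A$. Choose $L$ with $L_y=F_\lambda$. Choose $\VV$ such that $\hat\VV_y$ is the projective cover of the simple $\hat\Lambda_x\otimes\OO_\lambda$-module $M$. Let $\tilde a,\tilde b$ be units of $R'_L$ which reduce to $a,b$ at $y$ and are congruent to $1$ modulo $I$ at the other primes above $Z$. The image of $\{\tilde a,\tilde b\}$ in $K_2(\Lambda')$ lifts the given generator.
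\end{proof}

\begin{proof}[Proof of Theorem \ref{congruence}]
Consider the exact sequence
$$K_2(\Lambda')\to K_2(\Lambda/I\Lambda)\to K_1(\Lambda',I)\to K_1(\Lambda').$$
By (\ref{K1}) and (\ref{K2}), the class of $g$ in $K_1(\Lambda',I)$ is an $N$-th power. Since $m\geq3$, we have $K_1(\Lambda',I)=GL_m(\Lambda',I)/E_m(\Lambda',I)$ (\cite{Va}). The group $E_m(\Lambda',I)$ is generated by conjugates of the matrices $e_{ij}(b)=e_{ij}(b/N)^N$ with $b\in I\Lambda'$. The theorem follows.
\end{proof}

Let $g\in SL_m(A)$. For a tuple $c=(c_1,\dots,c_s)$ in $M_m(A)$ with all $1+c_j$ invertible, put
\begin{equation}\label{fh}
f(c)=\prod_j\Nrd(1+c_j),\qquad h(c)=g\cdot\prod_j(1+c_j)^{Nr}\cdot\diag\big(f(c)^{-N},1,\dots,1\big).
\end{equation}
Then $h(c)\in SL_m(A)$, and the classes of $g$ and $h(c)$ in $K_1(A)$ differ by an $N$-th power.

\begin{cor}\label{solution}
Let $g$ be as in (\ref{congruence}). Then there is a tuple $c$ in $M_m(I\Lambda')$ with $f(c)=1$ and $h(c)=1$.
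\end{cor}

\begin{proof}
By (\ref{congruence}), we can write $g^{-1}=\prod(1+c_j)^{Nr}$. Then $f(c)$ is a root of unity of $\ell$-power order which is congruent to $1$ modulo $I$. So $f(c)=1$.
\end{proof}

\section{Reduced Whitehead groups over two dimensional complete fields}\label{twodim}

\begin{prop}\label{complete}
Let $\OO$ be a complete regular local ring of dimension $2$ with maximal ideal $(t_1,t_2)$ and field of fractions $F$. Suppose that the residue field $\kappa$ is finite of characteristic $p\neq\ell$, and that $A$ is unramified on $\OO[1/t_1t_2]$. Then $SK_1(A)=1$.
\end{prop}

\begin{proof}
By comparing residues (cf.\ \cite{Sal}), the class of $A$ is
$$(\chi_1,t_1)+(\chi_2,t_2)+(t_1,t_2)_e,$$
where the $\chi_i$ are unramified characters and $\mu_e\subset\kappa$. Let $\kappa'/\kappa$ be a finite extension containing $\mu_r$ and splitting the $\chi_i$. Let $\tilde\OO$ be obtained from the corresponding \'etale extension of $\OO$ by adjoining $\tau_i=t_i^{1/r}$, and let $\Gamma$ be the Galois group of its field of fractions over $F$. The class of $A$ comes from $H^2(\Gamma,\mu_r)$. So we may assume that $A=\Lambda\otimes F$, where
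$$\Lambda=\bigoplus_{\gamma\in\Gamma}\tilde\OO u_\gamma$$
is a crossed product whose cocycle takes values in $\mu_r$.

Let $\mathfrak o\subset\tilde\OO$ be the closed subring generated by the Teichm\"uller representatives, and put $H=\bigoplus\mathfrak o u_\gamma$. The elements $\tau_1,\tau_2$ form a regular sequence of normal elements in the radical of $\Lambda$. The quotient $\Lambda/(\tau_1,\tau_2)=H/pH$ is semisimple, since the inertia group has order prime to $p$. Hence $\Lambda$ and the $\Lambda/\tau_i\Lambda$ have finite global dimension.

The indecomposable projective $\Lambda$-modules are the $M_j=\tilde\OO\otimes_{\mathfrak o}V_j$, where the $V_j$ are the indecomposable projective $H$-modules. Those of $\Lambda/\tau_i\Lambda$ are the $M_j/\tau_iM_j$. Each $H$-module $\tau_iV_j$ is isomorphic to some $V_{j'}$. Form a graph on the indices $j$, with an edge from $j$ to $j'$ for each pair $(i,j)$. This graph is connected, because $\mathrm{Hom}_\Lambda(M_j,M_{j'})\neq0$ and $M_{j'}$ has a filtration with graded pieces $\tau_1^a\tau_2^b\,(V_{j'}/pV_{j'})$.

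Put $\Lambda^\circ=\Lambda[1/t_1t_2]$ and $M_j^\circ=M_j[1/t_1t_2]$. Call an isomorphism $M_j^\circ\to M_{j'}^\circ$ \emph{monomial} if it is induced by an $H$-isomorphism $V_j\to\tau_1^a\tau_2^bV_{j'}$. Let $\Omega$ be the group of monomial automorphisms of $M_1^\circ$.

Let $\xi\in SK_1(A)$. The ring $\Lambda^\circ$ is Azumaya over a Dedekind domain, so the boundary of $\xi$ in the localization sequence is determined by the valuations of $\Nrd(\xi)$. Hence $\xi$ lifts to $K_1(\Lambda^\circ)$. Now consider the exact sequence
$$K_1(\Lambda)\to K_1(\Lambda^\circ)\xrightarrow{\ \partial\ } G_0(\Lambda/t_1t_2\Lambda)\to K_0(\Lambda).$$
The third group is generated by the classes $[M_j/\tau_iM_j]$, that is, by the edges of the graph. The last map sends an edge to the difference of its end points. So $\partial\xi$ is a sum of closed walks. Composing monomial isomorphisms along a closed walk gives a monomial automorphism whose image under $\partial$ is the class of the walk. Since the graph is connected, $\xi$ is the product of the class of some $\omega\in\Omega$ and an element of $K_1(\Lambda)$.

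The group $K_1(\Lambda)$ is generated by $K_1(H)$, which we absorb in $\omega$, and by the pro-$p$ group $1+\mathrm{rad}(\Lambda)$. Thus $\xi/\omega$ is an $N$-th power in $K_1(A)$ for every $N$.

Let $F_1$ be the completion of $F$ at $(t_1)$ and $D=\mathrm{End}_{A\otimes F_1}(M_1\otimes F_1)$. The rank two valuation with parameters $\tau_1,\tau_2$ filters $M_1\otimes F_1$, with graded pieces the simple $H$-modules $\tau_1^a\tau_2^b\,(V_1/pV_1)$. The leading term of a nonzero element of $D$ is an isomorphism of $V_1/pV_1$ onto one of these pieces. So $D$ is a division algebra, and taking leading terms gives a homomorphism $D^*\to\Omega/\Omega_1$ which extends the projection of $\Omega$. Here $\Omega_1$ is the pro-$p$ group of automorphisms of $V_1$ which are trivial modulo $p$.

The residue field of $F_1$ is a local field. By (\ref{cdvf}), $\xi$ is trivial in $K_1(A\otimes F_1)=(D^*)^{\mathrm{ab}}$. Hence $\omega$ is an $N$-th power in $(\Omega/\Omega_1)^{\mathrm{ab}}$, and therefore in $\Omega^{\mathrm{ab}}$. So $\xi$ is an $N$-th power for every $N$, and $\xi=1$ by (\ref{powers}).
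\end{proof}

\section{Reduced Whitehead groups over function fields of curves over local fields}\label{localsec}

\begin{theorem}\label{local}
Let $k$ be a nonarchimedean local field of residue characteristic not $\ell$, and let $F=k(C)$. Then $SK_1(A)=1$.
\end{theorem}

\begin{proof}
We may assume that $A$ is not split. Let $\xi\in SK_1(A)$ and fix $N$. By (\ref{powers}), it suffices to show that $\xi$ is an $N$-th power. We use the data of \S\ref{recip}, with $K=k$. Let $\pi$ be a parameter of $k$.

Choose a regular projective model $\XX$ of $C$ on which the special fibre and the ramification locus of $A$ form a divisor with strict normal crossings. Let $\Lambda$ be a maximal $\OO_\XX$-order in $A$; it is a reflexive sheaf. Let $Z$ be a reduced divisor containing the special fibre, the ramification locus and the poles of $g_0$. Let $W$ be the support of $A$ relative to $Z\cap C$. It is nonempty by (\ref{support}(i)). For $y\in W$, write $\OO_y$ for the valuation ring of $k(y)$.

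\smallskip\noindent\emph{Step 1: a sufficient condition.}
By (\ref{support}(iii)), a monic polynomial of degree $n$ whose coefficients are uniformly close enough on $W$ to those of $P_0$ is admissible. Apply (\ref{chain}) with $Y$ a large power of $\pi$. We get an integer $e$ such that $(T\,|\,P)$ is an $N$-th power whenever $P$ is monic of degree $n$, $P(0)=1$, and the coefficients of $P-P_0$ are bounded by $|\pi|^e$ on $W$.

Let $\II$ be a sufficiently large power of the ideal sheaf of $Z$. Taking for $P$ the reduced characteristic polynomial of $hg_0$, we obtain:

\smallskip
$(\star)$ \emph{Let $h\in SL_m(A)$. If $h(y)\in1+M_m(\II\Lambda)\otimes\OO_y$ for all $y\in W$, then the class of $h$ is an $N$-th power.}

\smallskip\noindent\emph{Step 2: the choice of a representative.}
Let $\mathcal D$ be the set of valuations given by the prime divisors of $\XX$. Represent $\xi$ by an element of $SL_m(A)$, and let $\Sigma\subset\mathcal D$ consist of its poles and the components of $Z$.

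The functions whose poles outside $\Sigma$ are split points of $C$ are dense in $\prod_\Sigma F_x$. Indeed, they include the traces of the elements $1/\varphi$, with $\varphi\in K'(C)$ as in (\ref{zeros}). By (\ref{approx}), $\xi$ therefore has a representative $g$ such that $g\equiv1$ modulo $\II\Lambda$ at the generic points of $Z$, and all poles of $g$ are split points of $C$.

Let $\PP$ be the finite set of closed points of $\XX$ which lie on two components of $Z$ or on a pole of $g$. At all other closed points, $g-1\in M_m(\II\Lambda)$.

\smallskip\noindent\emph{Step 3: local relations.}
Let $\mm\in\PP$. Write $\hat\OO_\mm$ for the completed local ring, and $\mm$ also for its maximal ideal. The height one primes of $\hat\OO_\mm$ not containing $\pi$ are the closed points of $C$ specializing to $\mm$. Infinitely many of these have residue field containing $K'$, and so are split. Inverting one split prime, we obtain a Dedekind domain as in \S\ref{orders}.

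By (\ref{complete}), the class of $g$ is trivial over the field of fractions of $\hat\OO_\mm$. By (\ref{solution}), there is a tuple $c_\mm=(b_{j,\mm}/\delta_\mm)_j$ with
$$f(c_\mm)=1,\qquad h(c_\mm)=1.$$
Here $b_{j,\mm}\in M_m(\II\Lambda)\otimes\hat\OO_\mm$, and $\delta_\mm\in\mm$ is a product of split primes. We may assume that $\delta_\mm$ is an $r$-th power, that $\delta_\mm(g-1)\in M_m(\II\Lambda)\otimes\hat\OO_\mm$, and that the tuples $c_\mm$ all have the same length.

For $y\in W$ specializing to $\mm$, let $|\mm(y)|<1$ be the maximum of $|a(y)|$ over $a\in\mm$. We claim that there is an integer $\nu$ with
\begin{equation}\label{loj}
|\delta_\mm(y)|\geq|\mm(y)|^\nu\quad\text{for all such }y.
\end{equation}
Let $t$ be a prime factor of $\delta_\mm$. Take a function on $C$ whose only pole is the split point defined by $t$. It has the form $a/(t^i\pi^j)$ with $i>0$ and $a\in\hat\OO_\mm$ prime to $t$, and it is bounded on $W$ by (\ref{support}(ii)). Since $(a,t)$ contains a power of $\pi$, it follows that $|t(y)|$ is bounded away from $0$. So $|\delta_\mm(y)|$ is bounded below by a power of $|\pi|$. Since $(\pi,\delta_\mm)$ contains a power of $\mm$, this gives (\ref{loj}).

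\smallskip\noindent\emph{Step 4: approximation.}
Let $X_i$ be the components of the special fibre, and $\tilde X_i\to X_i$ the cyclic covers given by the residues of $A$. Their degrees divide $r$. Call a closed point of $X_i\setminus\PP$ \emph{harmless} if it splits completely in $\tilde X_i$. At such a point, $A$ becomes unramified over the henselian local ring, and hence split. So no point of $W$ specializes to a harmless point.

By Chebotarev's theorem, each $X_i$ has a harmless point. Take a horizontal curve through one such point on each $X_i$. The union of these curves is ample, so its complement is an affine scheme $\Spec R$. It contains every closed point of $\XX$ which is not harmless.

Let $M$ be a large integer. We construct $\delta\in R$ with $\delta\equiv\delta_\mm \bmod \mm^M$ for all $\mm\in\PP$, and with all its other zeros on the special fibre harmless. We work on the part of $\tilde X_i$ above $\Spec R$. By Dirichlet's theorem, every ray class of this affine curve contains an unramified prime of degree one over $X_i$. So there is a regular function on it which approximates, above each $\mm\in\PP\cap X_i$, a $[\tilde X_i:X_i]$-th root of $\delta_\mm$ in $\hat\OO_\mm$, and whose other zeros lie above harmless points. The norm of this function to $X_i$ approximates the $\delta_\mm$, and its other zeros are harmless. The $X_i$ meet only in $\PP$. Hence, if the approximations are close enough, these norms glue and lift to an element $\delta$ as required.

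Choose sections $b_j$ of $M_m(\II\Lambda)$ over $\Spec R$ which are congruent to the $b_{j,\mm}$ modulo $\mm^MM_m(\II\Lambda)$. Put $c=(b_j/\delta)_j$. We check that $h(c)$ satisfies $(\star)$.

Let $y\in W$. If $y$ specializes to a point outside $\PP$, then this point lies in $\Spec R$ and $\delta$ is a unit there, so the condition holds.

Suppose that $y$ specializes to $\mm\in\PP$. Comparing with $c_\mm$, we find that $f(c)-1$ and $g\prod(1+c_j)^{Nr}-1$ lie in
$$\mm^M(\delta\delta_\mm)^{-e'}\II\qquad\text{and}\qquad \mm^M(\delta\delta_\mm)^{-e'}M_m(\II\Lambda)$$
respectively, where $e'\geq1$ is independent of $M$. Take $M\geq2e'\nu$. By (\ref{loj}), $|\delta(y)|=|\delta_\mm(y)|$ and $|\mm(y)|^M\leq|\delta(y)\delta_\mm(y)|^{e'}$. So the condition holds at $y$ as well.

By $(\star)$, the class of $h(c)$ is an $N$-th power, and hence so is $\xi$.
\end{proof}

\section{Reduced norms of locally split algebras}\label{split}

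Let $K$ be a global field, $F=K(C)$ and $F_v=K_v(C)$. A Brauer class over a finite extension $E$ of $F$ is \emph{locally split} if it vanishes over $E\otimes_FF_v$ for every place $v$ of $K$.

We first set up a notion of closeness. Let $\gamma\in\Br(F)$ have $\ell$-power order. Let $P_0\in K[T]$ be monic and separable of even degree, with $P_0(0)=1$, such that $F[T]/(P_0)$ splits $\gamma$. By (\ref{zeros}), there is a closed point $\infty$ of $C$ at which $\gamma$ is unramified and $\gamma(\infty)=0$. Let $R$ be the ring of $C\setminus\{\infty\}$. Let $z\in R$ be nonconstant and vanish on the ramification of $\gamma$, and let $Z$ be its set of zeros. Let $W_v$ be the support of $\gamma_{F_v}$ relative to $Z$.

These sets have the following properties.
\begin{enumerate}
\item[(W1)] Every element of $R$ is bounded on each $W_v$.
\item[(W2)] Given $a\in R$, we have $|a|\leq1$ and $|z|<1$ on $W_v$ for almost all $v$.
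\item[(W3)] $W_v$ is empty for infinitely many $v$.
\end{enumerate}
Property (W1) follows from (\ref{support}(ii)). For almost all $v$, the class $\gamma$ extends to the complement of the closure of $Z$ in a smooth model of $C$ at $v$. The Brauer group of the ring of integers of a local field is zero, so every point of $W_v$ then specializes into the closure of $Z$. This gives (W2). Finally, $W_v$ is empty if $P_0$ has a root in $K_v$, which gives (W3).

Let $S$ be a finite set of places containing the archimedean ones, and let $\epsilon>0$. Let $V(S,\epsilon)$ be the set of products $za$, where $a\in F$ is regular at $Z$ and
$$|a|<\epsilon\ \text{ on } W_v \text{ for } v\in S,\qquad |a|\leq1\ \text{ on } W_v \text{ for } v\notin S.$$

\begin{lemma}\label{near}
For every large enough $S$ there is $\epsilon>0$ with the following property. If $P\in F[T]$ is monic of the same degree as $P_0$ and the coefficients of $P-P_0$ lie in $V(S,\epsilon)$, then $P$ is separable and $\gamma$ is locally split over $F[T]/(P)$.
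\end{lemma}

\begin{proof}
The polynomial $P$ specializes to $P_0$ at $Z$, so it is separable. Take $S$ so large that, outside $S$, $P_0$ is integral with separable reduction and $|z|<1$ on $W_v$. Then apply (\ref{support}(iii)) at each place.
\end{proof}

\begin{lemma}\label{twonorms}
Suppose that $A$ is locally split. Let $B$ be a central simple algebra of degree $\ell$ over $F$. Then $F^*=\Nrd(A^*)\cdot\Nrd(B^*)$.
\end{lemma}

\begin{proof}
We use the notation above, with $\gamma$ the class of $B$. Let $a\in F^*$. Multiplying by an $r$-th power, we may assume that $a\in R$.

The residues of $A$ at the closed points of $C$ are locally trivial, so they vanish. The same then holds for the values of $A$ at these points. So a maximal $R$-order $\Lambda$ of $A$ is Azumaya, and it is split at every prime. Let $\mathfrak M\subset\Lambda$ be a right ideal of reduced norm $aR$. Then $q=a^{-1}\Nrd$ is a polynomial map from $\mathfrak M$ to $R$. Choose $x_0\in\mathfrak M$ which generates $\mathfrak M/z\mathfrak M$ and satisfies $q(x_0)\equiv1 \bmod z$. Then
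$$q(x_0+zw)=1+z\,\psi(w)$$
for a polynomial map $\psi:\mathfrak M\to R$.

For each place $v$ we have $\Lambda\otimes_KK_v=\mathrm{End}(\mathfrak P)$, for a projective module $\mathfrak P$ over $R\otimes_KK_v$. Moreover $\mathfrak M\otimes_KK_v=\mathrm{Hom}(\mathfrak P,\mathfrak P')$, with $\mathfrak P'\subset\mathfrak P$ and $\det\mathfrak P'=a\det\mathfrak P$. By Steinitz's theorem, there is an isomorphism $\mathfrak P\to\mathfrak P'$ of determinant $a$. The map $SL(\mathfrak P)\to SL(\mathfrak P/z\mathfrak P)$ is surjective, so we can choose this isomorphism congruent to $x_0$ modulo $z$. Thus $\psi(w_v)=0$ for some $w_v\in\mathfrak M\otimes_KK_v$.

Choose a large $S$, and models $R_S$ and $\mathfrak M_S$ over the $S$-integers, such that $\psi$ is defined over $R_S$ and the elements of $R_S$ are bounded by $1$ on $W_v$ for $v\notin S$. Choose $\epsilon$ as in (\ref{near}), and $v_0\notin S$ with $W_{v_0}$ empty. The $w_v$ with $v\in S$ are linear combinations of finitely many elements of $\mathfrak M_S$. By strong approximation, we can approximate their coefficients by elements of $K$ which are integral outside $S\cup\{v_0\}$. By (W1), this gives $w\in\mathfrak M$ such that
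$$a'=a^{-1}\Nrd(x_0+zw)\in1+V(S,\epsilon).$$

Put $P=P_0+a'-1$. Then $a'$ is a norm from $F[T]/(P)$, and $B$ is locally split over this algebra. So $(a')\cdot[B]$ vanishes in $H^3(F_v,\mu_\ell^{\otimes2})$ for all $v$. By a theorem of Kato (\cite[Theorem 0.8]{Ka}), the map
$$H^3(F,\mu_\ell^{\otimes2})\to\prod_vH^3(F_v,\mu_\ell^{\otimes2})$$
is injective. Hence $(a')\cdot[B]=0$. Since $B$ has prime degree, $a'$ is a reduced norm from $B$ (\cite[Theorem 12.2]{MS}).
\end{proof}

\begin{prop}\label{good}
Every finite extension $E/F$ over which $A$ is locally split is good.
\end{prop}

\begin{proof}
A locally split algebra stays locally split over finite extensions. By (\ref{wang}), it therefore suffices to show that $\Nrd(A^*)=F^*$ whenever $A$ is locally split over $F$. We may assume that $\mu_\ell\subset F$ and that $A$ has period $\ell^k$ with $k\geq1$.

By the theorem of Merkurjev and Suslin (\cite{MS}), we have $\ell^{k-1}[A]=[B_1]+\dots+[B_s]$ with each $B_i$ of degree $\ell$. We use induction on $(k,s)$ in the lexicographic order. Over a finite extension $E$ which splits $B_1$, this pair decreases, so $\Nrd(A_E^*)=E^*$. Taking norms, we get $\Nrd(B_1^*)\subset\Nrd(A^*)$. The result follows from (\ref{twonorms}).
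\end{proof}

\section{Local-global principle for reduced Whitehead groups}\label{global}

\begin{theorem}\label{lgp}
Let $K$ be a global field of characteristic not $\ell$, and let $F=K(C)$. Then $SK_1(A)\to\prod_vSK_1(A\otimes F_v)$ is injective.
\end{theorem}

\begin{proof}
Let $\xi$ be in the kernel and fix $N$. By (\ref{powers}), it suffices to show that $\xi$ is an $N$-th power. We use the data of \S\ref{recip}, and the notation of \S\ref{split} with $\gamma=[A]$. Let $\Lambda$ be a maximal $R$-order in $A$. We choose $z$ so that also $zg_0\in M_m(\Lambda)$. Put $M=N+n$.

\smallskip\noindent\emph{Step 1: the choice of a representative.}
Represent $\xi$ by an element of $SL_m(A)$. Let $\Sigma$ consist of $Z$ and the primes of $R$ at which this element is not integral. The elements of $A$ which are integral at all primes of $R$ outside $\Sigma$ are dense in $\prod_\Sigma A\otimes F_x$. By (\ref{approx}), $\xi$ has a representative $g\in1+z^MM_m(\Lambda)$.

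For a tuple $u=(u_j)$ in $M_m(A)$, let $P_u$ be the reduced characteristic polynomial of $h(z^Mu)\,g_0$, with $h$ as in (\ref{fh}). Then $P_u(0)=1$.

Choose a large $S$, and models $R_S$ and $\Lambda_S$ over the $S$-integers, such that:
\begin{itemize}
\item $z\in R_S$, and $zg_0$ and $z^{-M}(g-1)$ lie in $M_m(\Lambda_S)$;
\item $\Lambda_S$ is projective over $R_S$, and the reduced characteristic polynomial on $M_m(\Lambda_S)$ is defined over $R_S$;
\item the elements of $R_S$ are bounded by $1$ on $W_v$ for $v\notin S$;
\item the forms $\Phi_k$ of (\ref{chain}) have $S$-integral coefficients, and (\ref{near}) applies to $S$.
\end{itemize}
The coefficients of the reduced characteristic polynomial are forms of degree at most $n$. Hence $z^{-M}(f(z^Mu)-1)$ is a polynomial over $R_S$ in the coordinates of $u$. The coefficients of $z^{-N}(P_u-P_0)$ are polynomials over $R_S$ in these coordinates and in $f(z^Mu)^{-1}$.

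\smallskip\noindent\emph{Step 2: local relations.}
Let $v\in S$ and $R_v=R\otimes_KK_v$. The order $\Lambda_v=\Lambda\otimes_KK_v$ is hereditary, and the class of $g$ in $K_1(A\otimes F_v)$ is trivial. By (\ref{solution}), there is a tuple $u_v$, having poles only at split primes of $R_v$, such that
$$f(z^Mu_v)=1,\qquad h(z^Mu_v)=1.$$
In particular $P_{u_v}=P_0$. We may assume that these tuples have the same length for all $v\in S$.

Every split prime $x$ of $R_v$ divides an element of $1+zR_v$ all of whose zeros are split. Indeed, let $L$ be a finite separable splitting field of $A\otimes F_v$. By (\ref{zeros}), there is $\varphi\in L$, integral over $R_v$ and congruent to $1$ modulo $z$, which vanishes above $x$ and whose other zeros have residue degree one. The norm of $\varphi$ has the required property. So we can write
$$u_{j,v}=\frac{b_{j,v}}{1+zd_v},\qquad b_{j,v}\in M_m(\Lambda_v),\ d_v\in R_v,$$
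where all zeros of $1+zd_v$ are split. By (\ref{support}(ii)), $|1+zd_v|$ is bounded away from $0$ on $W_v$.

\smallskip\noindent\emph{Step 3: approximation.}
Choose $v_0\notin S$ with $W_{v_0}$ empty. As in the proof of (\ref{twonorms}), choose $b_j\in M_m(\Lambda)$ and $d'\in R$ which are integral outside $S\cup\{v_0\}$, and whose coefficients approximate those of $b_{j,v}$ and $d_v$ for $v\in S$. Put $u_j=b_j/(1+zd')$.

For $v\notin S$, the coordinates of $u$ are bounded by $1$ on $W_v$, and $|f(z^Mu)|=1$ there. For $v\in S$, the coordinates of $u$ are uniformly close on $W_v$ to those of $u_v$, which are bounded. Hence, for any given $\epsilon'>0$, we can arrange that the coefficients of $P_u-P_0$ lie in $z^{N-1}V(S,\epsilon')$.

By the unit theorem, there is $\lambda\in K^*$ which is a unit outside $S\cup\{v_0\}$ and is as small as we like at $S$. Put $Y=\lambda z$ and write
$$P_u=P_0+Y^{N-1}(X_1T+\dots+X_{n-1}T^{n-1}).$$
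Let $\epsilon$ be as in (\ref{near}). We choose first $\lambda$ and then $\epsilon'$ so small that the coefficients of all the $\Phi_k(X,Y)$ lie in $V(S,\epsilon)$. By (\ref{near}) and (\ref{good}), the polynomials $P_0+\Phi_k(X,Y)$ are good. They specialize to $P_0$ at $Z$, so they are admissible.

By (\ref{chain}), $(T\,|\,P_u)$ is an $N$-th power. This symbol is the class of $h(z^Mu)\,g_0$, which differs from $\xi$ by an $N$-th power.
\end{proof}

\section{Suslin's conjecture for function fields of curves over global fields}\label{conseq}

We now drop the assumption that the degree of $A$ is a prime power. Passing to primary components in (\ref{lgp}) and (\ref{local}) gives Theorems \ref{B} and \ref{C}.

\begin{theorem}\label{surfaces}
Let $F$ be the function field of a surface over a finite field of characteristic $p$, and $A$ a central simple algebra over $F$ of index prime to $p$. Then $SK_1(A)=1$.
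\end{theorem}

\begin{proof}
The group $SK_1(A)$ has exponent prime to $p$, so we may replace $F$ by a finite purely inseparable extension. We may then assume that $F=K(C)$, with $K$ a global field of characteristic $p$ and $C$ smooth, projective and geometrically connected. Every completion of $K$ has residue characteristic $p$. The theorem follows from Theorems \ref{B} and \ref{C}.
\end{proof}

Equivalently, $R$-equivalence on $SL_1(A)(F)$ is trivial. For $m\geq2$, the group $SL_m(A)$ is generated by elementary matrices, so the Kneser--Tits problem has a positive answer for these groups (cf.\ \cite{Gi}).

\begin{theorem}\label{numberfields}
Let $K$ be a number field, $F=K(C)$ and $A$ a central simple algebra over $F$. For a prime $p$, let $A_p$ be the $p$-primary component of $A$. Then the map
$$SK_1(A)\to\prod_{p\mid\ind(A)}\ \prod_{v\mid p}SK_1(A_p\otimes K_v(C))$$
is injective. In particular, $SK_1(A)=1$ if $\ind(A_p\otimes K_v(C))$ divides $p$ for all odd $p$ and all $v\mid p$, and $\ind(A_2\otimes K_v(C))$ divides $4$ for all $v\mid2$.
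\end{theorem}

\begin{proof}
Apply (\ref{lgp}) to each $A_p$. At an archimedean place the index is at most $2$, so the local group is trivial. At a finite place not above $p$, it is trivial by (\ref{local}).

For the last assertion, the local groups of prime index vanish by Wang's theorem. For an algebra of degree $4$ over a field of characteristic not $2$, $SK_1$ embeds in a quotient of the fourth Galois cohomology group with coefficients $\mathbb Z/2$ (\cite{Me}). This group is zero for $K_v(C)$ when $v$ is finite.
\end{proof}

\end{document}
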